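\documentclass[11pt, a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cE}{\mathcal{E}_\lambda}

\begin{document}
\title{\bf\Large Minimality of the Degree One Vortex\\
in the Type II Abelian Higgs Model on $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the abelian Higgs (magnetic Ginzburg--Landau) energy on $\R^2$.
For every coupling constant $\lambda>1$ we prove that the symmetric vortex is
the only minimizer of degree one, up to translations and gauge transformations.
This settles the degree $\pm1$ case of the conjecture of Jaffe and Taubes on
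minimizers in the whole type II range; Rivi\`ere had proved it for large
$\lambda$. As an application, we find the least energy of a non-vacuum solution
of the Ginzburg--Landau equations.
\end{abstract}

\section{Introduction}

Let $\phi$ be a complex valued function and $A=A_1dx_1+A_2dx_2$ a real one-form
on $\R^2$. Put $D=d-iA$, $B=\partial_1A_2-\partial_2A_1$ and
$\la z,w\ra=\mathrm{Re}(\bar zw)$. The {\it abelian Higgs energy} with coupling
constant $\lambda>0$ is
\begin{equation}\label{E}
E(\phi,A)=\frac12\int_{\R^2}\Big(|D\phi|^2+B^2+\frac\lambda4(1-|\phi|^2)^2\Big)dx .
\end{equation}
We denote by $\mathcal C$ the set of pairs $(\phi,A)$ of class $H^1_{loc}$ with
finite energy. The energy is invariant under translations, under gauge
transformations $(\phi,A)\mapsto(e^{i\zeta}\phi,A+d\zeta)$, and under the
conjugation $(\phi,A)\mapsto(\bar\phi,-A)$. Each pair in $\mathcal C$ has a
{\it degree}
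\begin{equation}\label{N}
N(\phi,A)=\frac1{2\pi}\int_{\R^2}\Big(2\la iD_1\phi,D_2\phi\ra+(1-|\phi|^2)B\Big)dx,
\end{equation}
which is the winding number of $\phi$ at infinity (see Lemma \ref{lem:cut}).
Critical points of $E$ solve the Ginzburg--Landau equations
\begin{equation}\label{GL}
D_1^2\phi+D_2^2\phi=\frac\lambda2(|\phi|^2-1)\phi,\qquad
\partial_2B=J_1,\qquad \partial_1B=-J_2,
\end{equation}
where $J=\la i\phi,D\phi\ra$.

In polar coordinates, a symmetric pair of degree one has the form
\begin{equation}\label{vortex}
\phi_0=f(r)e^{i\theta},\qquad A_0=(1-q(r))\,d\theta .
\end{equation}
For such a pair (\ref{GL}) becomes the system of O.D.E.'s
\begin{equation}\label{ODE}
f''+\frac1rf'-\frac{q^2}{r^2}f+\frac\lambda2(1-f^2)f=0,\qquad
q''-\frac1rq'-f^2q=0 .
\end{equation}
By the work of Plohr \cite{P} and of Berger and Chen \cite{BC} (see also the
summary in \cite{GS}), for every $\lambda>0$ there is a solution of (\ref{ODE})
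for which $(\phi_0,A_0)$ is smooth on $\R^2$, has finite energy, and satisfies
\begin{equation}\label{BC}
\begin{gathered}
f(0)=0,\quad f'(0)>0,\quad q(0)=1,\quad f(\infty)=1,\quad q(\infty)=0,\\
f'>0\quad\text{and}\quad q'<0\quad\text{on }(0,\infty).
\end{gathered}
\end{equation}
We fix such a solution, call $(\phi_0,A_0)$ the {\it symmetric vortex}, and
write $\cE=E(\phi_0,A_0)$.

For $\lambda=1$, Bogomolny \cite{B} showed that $E\ge\pi|N|$, and Taubes
\cite{T} classified the pairs that attain this bound. For $\lambda>1$, the range
of type II superconductors, the bound is no longer sharp. Jaffe and Taubes
\cite{JT} conjectured that in this range stable solutions occur only in the
degrees $0$ and $\pm1$, and that they are symmetric. The variational form of the
conjecture, studied in \cite{R,PR}, says that for $\lambda>1$ the minimizers of
degree $\pm1$ are the symmetric vortex and its conjugate, and that there is no
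minimizer of degree $|N|\ge2$. Rivi\`ere \cite{R} proved this for sufficiently
large $\lambda$ by an asymptotic analysis; see also the book of Pacard and
Rivi\`ere \cite{PR}. Gustafson and Sigal \cite{GS} proved that the symmetric
vortex is linearly stable for all $\lambda$, and that the symmetric solutions of
higher degree are unstable for $\lambda>1$. Linear stability gives no
information on distant competitors, and (\ref{GL}) does have non-symmetric
solutions of finite energy, as Ting and Wei \cite{TW} showed. For the equation
without magnetic field, Mironescu \cite{M} proved the symmetry of degree one
solutions. The corresponding minimality question for chiral skyrmions has
recently been answered in several ranges of the parameters \cite{DMSS,D,L}. To
our knowledge, the minimality of the magnetic vortex for general $\lambda>1$ has
remained open.

Our main result is the following.

\begin{thm}\label{thm:1}
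Let $\lambda>1$. Every $(\phi,A)\in\mathcal C$ with $N(\phi,A)\ne0$ satisfies
$$E(\phi,A)\ge\cE .$$
Equality holds if and only if $(\phi,A)$ is obtained from $(\phi_0,A_0)$ or
$(\bar\phi_0,-A_0)$ by a translation and a gauge transformation. In particular,
$E$ attains its infimum in degree one, and the minimizer is unique up to these
symmetries.
\end{thm}

\begin{rem}
The theorem concerns global minimizers. We do not classify the local ones, and
we do not prove the other half of the conjecture, namely that the infimum is not
attained for $|N|\ge2$.
\end{rem}

\begin{rem}
We do not assume that (\ref{ODE}), (\ref{BC}) has only one solution. This
follows from Theorem \ref{thm:1} for all $\lambda>1$. Alama, Bronsard and Giorgi
\cite{ABG} proved uniqueness for $\lambda$ above an explicit constant.
\end{rem}

The plan of the proof has a parallel in Jiang's work \cite{J} on harmonic maps with
potential. There an unknown solution is compared with a reference solution
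through a Pohozaev identity, the sign is decided by a qualitative analysis of an
O.D.E., and auxiliary variational problems supply the solutions to be compared.
Here the reference solution is the symmetric vortex, centered at a zero of the
unknown solution. We divide $\phi$ by $f$ and write a Pohozaev identity for the
quotient, which is Mironescu's device \cite{M}, and we split the energy as
Lassoued and Mironescu do \cite{LM}. With a magnetic field this Pohozaev
identity has no sign. The new step is to add it to the energy difference with
the weight $b/q$, where $b$ is the magnetic field of the vortex. This weight
turns the magnetic terms into a perfect square. What remains is a quadratic form
in $|\phi|^2/f^2-1$, whose positivity follows from pointwise inequalities for
$f$ and $q$.

Section 2 collects standard facts on solutions of (\ref{GL}). In Section 3 we
prove the inequalities for $f$ and $q$. In Section 4 we derive the Pohozaev
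identity and show that every solution with a zero has energy at least $\cE$. In
Section 5 we produce such solutions by minimizing on large tori. Theorem
\ref{thm:1} is proved in Section 6, and Section 7 contains two applications.\\

\noindent\textbf{Convention:} From now on $\lambda>1$. We set $t=\log r$ and
$L=\lambda r^2$. The subscripts $t$ and $\theta$ denote derivatives, except on
$D$ and $A$, where they denote components. The disc of radius $R$ about the
origin is $U_R$.

\section{The solutions of finite energy}

We use the following regularity statement; see \cite[Chapter V]{JT}.

\begin{prop}\label{prop:reg}
$(a)$ Every weak solution of (\ref{GL}) of class $H^1_{loc}$ is gauge equivalent
to a smooth solution.

$(b)$ Let $(\phi,A)$ be a smooth solution on $U_2$ with $|\phi|\le1$ and with
energy at most $\Lambda$ there. Then each derivative of $B$ and each covariant
derivative of $\phi$ is bounded on $U_1$ by a constant depending only on its
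order, on $\lambda$ and on $\Lambda$.
\end{prop}

Both parts follow by passing to the Coulomb gauge on a disc. In that gauge
$\|A\|_{H^1}\le C\|B\|_{L^2}$, and (\ref{GL}) is a semilinear elliptic system to
which the usual bootstrap applies.

\begin{lem}\label{lem:max}
A smooth solution of (\ref{GL}) on $\R^2$ with finite energy satisfies
$|\phi|\le1$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{sub}
\Delta|\phi|^2=2|D\phi|^2+\lambda|\phi|^2(|\phi|^2-1).
\end{equation}
Hence $\max\{|\phi|^2-1,0\}$ is subharmonic. It belongs to $L^2(\R^2)$, so it
vanishes by the mean value inequality on large discs.
\end{proof}

\begin{lem}\label{lem:comp}
Let $(\phi_n,A_n)$ be smooth solutions on $U_n$ with $|\phi_n|\le1$,
$\phi_n(0)=0$, and energy at most $\Lambda$ on $U_n$. Then there is a smooth
solution $(\phi,A)$ on $\R^2$ with $\phi(0)=0$ and $E(\phi,A)\le\Lambda$.
\end{lem}

\begin{proof}
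Choose the radial gauge
$$A_n=\Big(\int_0^1B_n(\sigma x)\,\sigma\,d\sigma\Big)(x_1dx_2-x_2dx_1).$$
By Proposition \ref{prop:reg}$(b)$, all derivatives of $A_n$, and then all
derivatives of $\phi_n$, are locally bounded uniformly in $n$. A subsequence
converges in $C^\infty_{loc}$, and Fatou's lemma bounds the energy of the limit.
\end{proof}

\section{Qualitative analysis of the radial O.D.E.}

Let $b=-q'/r>0$ be the magnetic field of the vortex and let $\gamma=f_t/f>0$.
The system (\ref{ODE}) reads
\begin{equation}\label{sys}
\gamma_t=q^2-\gamma^2-\frac L2(1-f^2),\qquad q_t=-r^2b,\qquad b_t=-f^2q .
\end{equation}
As $r\to0$ we have $\gamma\to1$ and $b\to b(0)\in(0,\infty)$. Since $b$ is
decreasing and square integrable on $\R^2$, it tends to $0$ at infinity.

The inequality $\gamma\le q$ in the first lemma appears in \cite{GS}. We include
a proof.

\begin{lem}\label{lem:a}
On $(0,\infty)$ we have
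$$\gamma\le q<1,\qquad 2b\ge1-f^2,\qquad L\ge4(1-\gamma).$$
Moreover, $2b(0)>1$.
\end{lem}

\begin{proof}
Put $z=q-\gamma$, $w=b-\frac\lambda2(1-f^2)$ and
$I=\exp\int_0^t(q+\gamma)\,dt$. By (\ref{sys}),
\begin{equation}\label{zw}
(Iz)_t=-r^2Iw,\qquad w_t=f^2\big((\lambda-1)\gamma-z\big).
\end{equation}
Suppose that $z<0$ on a maximal interval $(t_1,t_2)$, where
$-\infty\le t_1<t_2\le\infty$. Since $Iz\to0$ as $t\to t_1$, there is a point
$t_3\in(t_1,t_2)$ with $w(t_3)>0$. The function $w$ increases on $(t_1,t_2)$, so
$w\ge w(t_3)$ and $Iz$ decreases on $(t_3,t_2)$. Hence $t_2=\infty$, which
contradicts $w\to0$ at infinity. Thus $z\ge0$.

The function $2b-(1-f^2)$ has derivative $-2f^2z\le0$ and tends to $0$ at
infinity, so it is nonnegative. If it vanished at $r=0$, it would vanish
identically and so would $z$. Then (\ref{zw}) would give $w\equiv0$, which is
impossible for $\lambda>1$. Finally, $\gamma\le q$ gives $\gamma_t\ge-L/2$, and
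integration from $t=-\infty$ gives $1-\gamma\le L/4$.
\end{proof}

We now introduce the weight of the Pohozaev identity and two related functions:
$$m=\frac bq,\qquad M=rm,\qquad \delta=\frac{f^2}m-r^2m .$$
From (\ref{sys}) we obtain
\begin{equation}\label{m}
m_t=M^2-f^2=-\delta m,\qquad M_t=(1-\delta)M,\qquad (\log q)_t=-r^2m .
\end{equation}

\begin{lem}\label{lem:b}
On $(0,\infty)$ we have $0<\delta<1$. In particular $M<f<1$.
\end{lem}

\begin{proof}
In the variable $r$, (\ref{m}) says that
\begin{equation}\label{M}
M'=\frac Mr+M^2-f^2=(1-\delta)m .
\end{equation}
The condition $\delta\le0$ is equivalent to $M\ge f$. Wherever it holds,
$(\log(M/f))_t=1-\gamma-\delta>0$. So if it holds at one point, it holds at all
later points. Then $M'\ge M/r$, so $M\to\infty$, and $M'\ge M^2-1$ forces $M$ to
blow up at a finite radius. This contradiction shows that $\delta>0$.

Next, differentiating (\ref{M}) gives
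$$M''=\Big(\frac1r+2M\Big)M'-\frac M{r^2}-2ff' ,$$
which is negative wherever $M'\le0$. If $M'\le0$ at one point, then $M'$ is
negative and decreasing from there on, and $M$ eventually becomes negative.
Hence $M'>0$ everywhere, that is, $\delta<1$.
\end{proof}

The next lemma says that $b/(1-f^2)$ is nondecreasing.

\begin{lem}\label{lem:c}
On $(0,\infty)$ we have $2\gamma m\ge1-f^2$.
\end{lem}

\begin{proof}
Put
$$\beta=\frac{2b}{1-f^2},\qquad S=\frac q\gamma,\qquad
\Psi=\frac{r^2(1-f^2)}{2\gamma^2}.$$
Since $\beta/S=2\gamma m/(1-f^2)$, we must show that $S\le\beta$. By
(\ref{sys}),
\begin{equation}\label{bS}
(\log\beta)_t=\frac{f^2}m\Big(\frac\beta S-1\Big),\qquad
(\log S)_t=\gamma F,
\end{equation}
where
$$F=\Psi\Big(\lambda-\frac\beta S\Big)-(S^2-1).$$

Suppose that $S>\beta$ on a maximal interval $(t_1,t_2)$. As $t\to-\infty$ we
have $\beta/S\to2b(0)>1$, so $t_1$ is finite. At $t_1$ we have $S=\beta$ and
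$\beta_t=0$. Hence $S_t\ge0$ there, that is, $F(t_1)\ge0$.

We claim that $F\ge0$ on $[t_1,t_2)$. Consider a point of this interval where
$F=0$. There $S_t=0$, so $\gamma_t/\gamma=q_t/q=-r^2m$. Also
$$\frac{2\gamma f^2}{1-f^2}=\frac{f^2}m\cdot\frac\beta S\le\frac{f^2}m
=\delta+r^2m .$$
By Lemma \ref{lem:b},
$$(\log\Psi)_t=2-\frac{2\gamma f^2}{1-f^2}+2r^2m\ge2-\delta+r^2m>0 .$$
Since $\beta_t\le0$ and $\lambda-\beta/S\ge\lambda-1>0$, we get
$$F_t=\Psi_t\Big(\lambda-\frac\beta S\Big)-\frac{\Psi\beta_t}S>0$$
at that point. So $F$ cannot become negative, and the claim follows.

Thus $S$ is nondecreasing and $\beta$ is decreasing on $(t_1,t_2)$. It follows
that $t_2=\infty$ and that $\beta/S\le1-\varepsilon$ for some $\varepsilon>0$
and all large $t$. For such $t$, (\ref{bS}) and $\delta>0$ give
$$(\log\beta)_t\le-\varepsilon\frac{f^2}m\le-\varepsilon r^2m
=\varepsilon(\log q)_t .$$
Since $q\to0$, we conclude that $\beta\to0$. But $\beta\ge1$ by Lemma
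\ref{lem:a}, a contradiction.
\end{proof}

The coefficients of the quadratic form in Section 4 are built from
\begin{equation}\label{coef}
\begin{gathered}
y=\frac{f^2}{r^2m}=m+\frac\delta{r^2},\qquad
\tau=y\Big(\gamma+\frac\delta2\Big),\\
a=\gamma(2-2\delta-\gamma)+\frac L2\Big(y(1+\gamma)-1+\frac32f^2\Big).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:d}
On $(0,\infty)$ we have $a>0$ and
\begin{equation}\label{disc}
\frac34\,a+\tau\Big(a+\frac L2\Big)>\frac14(1-\delta+\gamma)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $K=m(1+\gamma)-1+\frac32f^2$. By Lemma \ref{lem:c},
\begin{equation}\label{K}
K\ge\frac{f^2}2+(1-f^2)\frac{1-\gamma}{2\gamma}>0 .
\end{equation}
Since $Ly=Lm+\lambda\delta\ge Lm+\delta$, we have $a\ge a_1+LK/2$, where
\begin{align*}
a_1&=\gamma(2-2\delta-\gamma)+\frac\delta2(1+\gamma)\\
&=(1-\delta)\gamma(2-\gamma)+\frac\delta2(1-\gamma)(1+2\gamma).
\end{align*}
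Both $\gamma$ and $\delta$ lie in $(0,1)$. Hence $a\ge a_1\ge(1-\delta)\gamma>0$,
and
$$\frac34a_1-\frac14(1-\delta+\gamma)^2
=-\Big(\gamma-\frac12\Big)^2+\frac\delta8(7-5\gamma-2\delta)
>-\Big(\gamma-\frac12\Big)^2 .$$
It therefore suffices to prove that
\begin{equation}\label{suff}
\frac38LK+\tau\Big(a+\frac L2\Big)\ge\Big(\gamma-\frac12\Big)^2 .
\end{equation}
Both terms on the left are positive. We distinguish two cases.

Case I: $\gamma\le\frac12$. Then $K\ge\frac12$ by (\ref{K}), and $L\ge2$ by
Lemma \ref{lem:a}. So the first term in (\ref{suff}) is at least $\frac38$,
while the right side is at most $\frac14$.

Case II: $\gamma>\frac12$. Then $(\gamma-\frac12)^2\le\gamma^2/4$. Using
$\tau\ge\gamma y$, $a\ge(1-\delta)\gamma$ and $L\ge\gamma r^2$, we find
$$\tau\Big(a+\frac L2\Big)\ge\gamma^2\Big((1-\delta)y+\frac{f^2}{2m}\Big).$$
We show that the last bracket is at least $\frac14$. If $\delta\ge\frac12$, this
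follows from $f^2/m\ge\delta$. If $\delta<\frac12$, the bracket is at least
$\frac12(m+f^2/m)$, because $y\ge m$. Now $m+f^2/m\ge\frac12$ is clear when
$m\ge\frac12$. When $m<\frac12$, Lemma \ref{lem:c} gives
$$m+\frac{f^2}m\ge\frac{1-f^2}2+2f^2\ge\frac12 .$$
This proves (\ref{suff}).
\end{proof}

\section{The Pohozaev identity relative to the vortex}

In this section $(\phi,A)$ is a smooth solution of (\ref{GL}) on $\R^2$ with
finite energy and $\phi(0)=0$. We work on the cylinder with coordinates
$(t,\theta)$. There
$$D_t^2\phi+D_\theta^2\phi=\frac L2(|\phi|^2-1)\phi,\qquad
D_tD_\theta-D_\theta D_t=-ir^2B,$$
and $2E(\phi,A)=\iint e\,dt\,d\theta$, where
$$e=|D_t\phi|^2+|D_\theta\phi|^2+r^2B^2+\frac L4(1-|\phi|^2)^2 .$$
For the vortex this density is
$e_0=f^2\gamma^2+f^2q^2+r^2b^2+\frac L4(1-f^2)^2$.

Set
\begin{gather*}
v=\frac\phi f,\qquad u=|v|^2,\qquad s=u-1,\\
X=|D_tv|^2,\qquad Y=|D_\theta v|^2,\qquad j=\la iv,D_\theta v\ra .
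\end{gather*}
Since $f_{tt}/f=q^2-\frac L2(1-f^2)$, the quotient $v$ satisfies
\begin{equation}\label{v}
D_t^2v+2\gamma D_tv+D_\theta^2v+q^2v=\frac L2f^2s\,v .
\end{equation}
The Pohozaev function of this equation is
$$\Pi=X-Y+q^2u-\frac L4f^2s^2 .$$
We write $\doteq$ for equality up to the $\theta$-derivative of a periodic
function.

\begin{lem}\label{lem:id}
We have
\begin{equation}\label{id}
e-e_0\doteq\Big(f^2\gamma s+m\Pi-M^2\big(\tfrac12ss_t+\gamma s^2\big)\Big)_t+G,
\end{equation}
where $G=(rB-Mj)^2+M^2\big(\tfrac34s_\theta^2+Q\big)$ and
\begin{equation}\label{Q}
Q=\Big(\frac{4\tau}{f^2}+u\Big)X+\frac12s_t^2+(1-\delta+\gamma)ss_t
+\Big(a+\frac L2|\phi|^2\Big)s^2 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. The energy difference.} We have
$|D_t\phi|^2=f^2(X+\gamma s_t+\gamma^2u)$ and $1-|\phi|^2=(1-f^2)-f^2s$. By
(\ref{sys}),
$$(f^2\gamma s)_t=f^2\gamma s_t+f^2\Big(\gamma^2+q^2-\frac L2(1-f^2)\Big)s .$$
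Therefore
\begin{equation}\label{s1}
e-e_0=(f^2\gamma s)_t+f^2(X+Y-q^2u)+r^2(B^2-b^2)+\frac L4f^4s^2 .
\end{equation}

\emph{Step 2. The Pohozaev identity.} Take the inner product of (\ref{v}) with
$D_tv$. The commutation relation gives
$$\la D_\theta^2v,D_tv\ra\doteq-\la D_\theta v,D_\theta D_tv\ra
=-\frac12Y_t-r^2Bj ,$$
so that
$$\frac12X_t+2\gamma X-\frac12Y_t-r^2Bj+\frac12q^2u_t\doteq\frac L8f^2(s^2)_t .$$
Since $(q^2)_t=-2r^2bq$ and $(Lf^2)_t=2(1+\gamma)Lf^2$, this means
\begin{equation}\label{poh}
\Pi_t\doteq-4\gamma X+2r^2(Bj-bqu)-\frac L2f^2(1+\gamma)s^2 .
\end{equation}
Multiply by $m$ and use $m_t=M^2-f^2$. The result is
$$0\doteq(m\Pi)_t+(f^2-M^2)\Pi+4m\gamma X-2rM(Bj-bqu)
+\frac L2mf^2(1+\gamma)s^2 .$$
We add this to (\ref{s1}). Using $rb=Mq$ and $mf^2=M^2y$, we obtain
\begin{equation}\label{s2}
\begin{split}
e-e_0\doteq{}&(f^2\gamma s+m\Pi)_t+(2f^2-M^2+4m\gamma)X+(rB-Mj)^2\\
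&+M^2(Y-j^2+q^2s)+M^2\Big(\frac L4f^2+\frac L2y(1+\gamma)\Big)s^2 .
\end{split}
\end{equation}

\emph{Step 3. The equation for the modulus.} The inner product of (\ref{v}) with
$v$ gives
\begin{equation}\label{amp}
Y-q^2=\frac12(s_{tt}+s_{\theta\theta})+\gamma s_t-X+q^2s-\frac L2|\phi|^2s .
\end{equation}
From $uY=j^2+\frac14s_\theta^2$ we get
$Y-j^2+q^2s=-s(Y-q^2)+\frac14s_\theta^2$. We insert (\ref{amp}) and use
$(M^2)_t=2(1-\delta)M^2$. This yields
\begin{align*}
M^2(Y-j^2+q^2s)\doteq{}&-\frac12(M^2ss_t)_t
+M^2\Big[\frac12s_t^2+\frac34s_\theta^2+(1-\delta-\gamma)ss_t\\
&\qquad+sX+\Big(\frac L2|\phi|^2-q^2\Big)s^2\Big].
\end{align*}
To remove the term $-q^2s^2$ we add the following identity, which comes from
(\ref{sys}) and (\ref{m}):
$$0=-(M^2\gamma s^2)_t+M^2\Big[2\gamma ss_t
+\Big(2(1-\delta)\gamma+q^2-\gamma^2-\frac L2(1-f^2)\Big)s^2\Big].$$
Now substitute into (\ref{s2}). Apart from the total derivatives and the square
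$(rB-Mj)^2$, the coefficient of $X$ is
$$2f^2-M^2+4m\gamma+M^2s=2m(\delta+2\gamma)+M^2u
=M^2\Big(\frac{4\tau}{f^2}+u\Big).$$
The coefficient of $ss_t$ is $M^2(1-\delta+\gamma)$, and by (\ref{coef}) that of
$s^2$ is $M^2(a+\frac L2|\phi|^2)$. This is (\ref{id}).
\end{proof}

\begin{lem}\label{lem:pos}
We have $Q\ge0$ everywhere, and $Q>0$ wherever $s\ne0$.
\end{lem}

\begin{proof}
At a zero of $v$ we have $s_t=0$, so $Q\ge as^2$ and $a>0$. At any other point
$X\ge s_t^2/(4u)$, and hence
$$Q\ge\Big(\frac34+\frac\tau{|\phi|^2}\Big)s_t^2+(1-\delta+\gamma)ss_t
+\Big(a+\frac L2|\phi|^2\Big)s^2 .$$
By Lemma \ref{lem:max} we have $|\phi|\le1$. So, by Lemma \ref{lem:d},
$$\Big(\frac34+\frac\tau{|\phi|^2}\Big)\Big(a+\frac L2|\phi|^2\Big)
\ge\frac34a+\tau\Big(a+\frac L2\Big)>\frac14(1-\delta+\gamma)^2 .$$
The quadratic form in $(s,s_t)$ is therefore positive definite.
\end{proof}

\begin{thm}\label{thm:zero}
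Let $(\phi,A)$ be a smooth solution of (\ref{GL}) on $\R^2$ with finite energy
and $\phi(0)=0$. Then $E(\phi,A)\ge\cE$. If equality holds, $(\phi,A)$ is gauge
equivalent to $(\phi_0,A_0)$ or to $(\bar\phi_0,-A_0)$.
\end{thm}

\begin{proof}
Let
$$\Phi(t)=\int_0^{2\pi}
\Big(f^2\gamma s+m\Pi-M^2\big(\tfrac12ss_t+\gamma s^2\big)\Big)d\theta .$$
We examine $\Phi$ at the two ends of the cylinder.

Since $\phi(0)=0$ and $f'(0)>0$, Taylor's formula gives, as $r\to0$,
\begin{equation}\label{taylor}
v=\ell(\theta)+O(r),\qquad D_\theta v=\ell_\theta(\theta)+O(r),\qquad D_tv=O(r),
\end{equation}
where $\ell=c_1e^{i\theta}+c_2e^{-i\theta}$ for some complex constants
$c_1,c_2$. Also $q\to1$, $m\to b(0)$, and $f,M\to0$. Hence
$$\lim_{t\to-\infty}\Phi(t)
=b(0)\int_0^{2\pi}\big(|\ell|^2-|\ell_\theta|^2\big)d\theta=0 .$$

For $r\ge1$ we have $f\ge f(1)>0$, and $m$, $M$, $\gamma$, $u$ are bounded. Each
of $X$, $Y$, $q^2$, $\gamma^2$, $r^2s^2$ and $s_t^2$ is then at most
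$C(e+e_0)$. Thus
$$|\Phi(t)|\le C\int_0^{2\pi}(e+e_0)\,d\theta\qquad\text{for }t\ge0 .$$
The right side is integrable in $t$, so $\Phi(t_k)\to0$ along some sequence
$t_k\to\infty$.

Integrate (\ref{id}) over $-k<t<t_k$. Since $G\ge0$ by Lemma \ref{lem:pos}, we
may let $k\to\infty$ and obtain
\begin{equation}\label{excess}
2\big(E(\phi,A)-\cE\big)=\iint G\,dt\,d\theta\ge0 .
\end{equation}

Suppose that equality holds. Then $Q\equiv0$, so $s\equiv0$ by Lemma
\ref{lem:pos}. Next $X\equiv0$ by (\ref{Q}), and $Y\equiv q^2$ by (\ref{amp}).
Choose the radial gauge, in which $A_t=0$. Then $v_t=0$, so $v=\ell(\theta)$ by
(\ref{taylor}). As $|\ell|\equiv1$, one of $c_1,c_2$ vanishes, and after a
constant gauge transformation $\phi=fe^{\pm i\theta}$. The equation $Y=q^2$ now
reads $(\pm1-A_\theta)^2=q^2$. Since $q>0$ and $A_\theta\to0$ as $r\to0$,
continuity gives $A_\theta=\pm(1-q)$.
\end{proof}

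\section{The solvability of the minimization problem on tori}

To apply Theorem \ref{thm:zero} to an arbitrary pair of nonzero degree, we need
a solution that has a zero and whose energy is essentially no larger. We first
make the pair a vacuum near infinity.

\begin{lem}\label{lem:cut}
Let $(\phi,A)\in\mathcal C$ and $N=N(\phi,A)$.

$(a)$ There are radii $R_k\to\infty$ such that $\phi$ has no zero on
$\partial U_{R_k}$ and has winding number $N$ there. In particular $N$ is an
integer.

$(b)$ For every $\varepsilon>0$ there is a pair
$(\tilde\phi,\tilde A)\in L^4_{loc}\times L^2_{loc}$, with $\tilde D\tilde\phi$
and $d\tilde A$ in $L^2$, which equals $(e^{iN\theta},Nd\theta)$ outside a disc
and satisfies $E(\tilde\phi,\tilde A)\le E(\phi,A)+\varepsilon$.
\end{lem}

\begin{proof}
Let $\mu$ be the integrand in (\ref{N}). Then $\mu\in L^1(\R^2)$ and
$d(J+A)=\mu\,dx$. For almost every $R$, the restriction of $\phi$ to
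$\partial U_R$ is of class $H^1$ and Stokes' formula holds on $U_R$. Since the
energy is finite, we can choose such radii $R=R_k\to\infty$ with
$$\varepsilon_k=\int_{\partial U_{R}}\big(|D\phi|^2+(1-|\phi|^2)^2\big)\to0 .$$
Let $\rho(\theta)$ be the modulus of $\phi$ on the circle. The $H^1$ norm of
$\rho-1$ with respect to arc length is at most $\sqrt{\varepsilon_k}$, so
$\rho\to1$ uniformly. For large $k$ write $\phi=\rho e^{i\chi}$ on the circle,
let $N_k$ be its winding number, and put $P=\chi_\theta-A_\theta$. Then
$\int_0^{2\pi}R^{-1}P^2d\theta\le C\varepsilon_k$, and
$$\int_{U_R}\mu\,dx=\int_0^{2\pi}(\rho^2P+A_\theta)\,d\theta
=2\pi N_k+\int_0^{2\pi}(\rho^2-1)P\,d\theta .$$
By the Cauchy--Schwarz inequality the last integral is $O(\varepsilon_k)$. Hence
$N_k=N$ for large $k$, which proves $(a)$.

Keep $(\phi,A)$ on $U_R$. For $r\ge R$ put $\sigma=\min\{r-R,1\}$ and replace
the pair by
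$$\big((1-\sigma)\rho+\sigma\big)e^{i\chi},\qquad
\big(\chi_\theta-(1-\sigma)P\big)d\theta .$$
The function and the tangential part of the one-form match across
$\partial U_R$. On $R<r<R+1$ the new magnetic field is $P/r$, and the squared
covariant derivative is at most
$(1-\rho)^2+Cr^{-2}(\rho_\theta^2+P^2)$. So this annulus carries energy
$O(\varepsilon_k)$, and there is no energy beyond it. Finally, $N\theta-\chi$ is
a periodic $H^1$ function of $\theta$. We multiply it by a radial cutoff equal
to $0$ near the origin and to $1$ for $r\ge R$, and apply the corresponding
gauge transformation. This gives $(b)$.
\end{proof}

Let $T_n=\R^2/(2n\mathbb Z)^2$, and let $\mathcal L$ be a Hermitian line bundle
of degree $N\ne0$ over $T_n$ with a smooth unitary connection $\nabla$. We
consider the energy (\ref{E}), integrated over $T_n$, on pairs consisting of an
$L^4$ section $\phi$ and a connection $\nabla-i\alpha$ with $\alpha\in L^2$.

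\begin{lem}\label{lem:torus}
The energy on $T_n$ has a minimizer. In a suitable gauge it is a smooth solution
of (\ref{GL}). It satisfies $|\phi|\le1$, and $\phi$ has a zero.
\end{lem}

\begin{proof}
Take a minimizing sequence. By the Hodge decomposition, and by gauge
transformations of the form $e^{i\pi k\cdot x/n}$ with $k\in\mathbb Z^2$, we may
assume that $d^*\alpha=0$ and that the harmonic part of $\alpha$ is bounded. The
energy bounds $d\alpha$ in $L^2$, hence $\alpha$ in $H^1$. It also bounds $\phi$
in $L^4$, and therefore $\nabla\phi=D\phi+i\alpha\phi$ in $L^2$. A subsequence
converges weakly in $H^1$ and strongly in $L^4$, and the limit is a minimizer by
lower semicontinuity.

The minimizer is a weak solution in the Coulomb gauge, so it is smooth as in
Proposition \ref{prop:reg}. Applying (\ref{sub}) at a maximum point of $|\phi|$
gives $|\phi|\le1$. A continuous section of a nontrivial line bundle has a zero.
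\end{proof}

\section{The proof of Theorem \ref{thm:1}}

Let $(\phi,A)\in\mathcal C$ have degree $N\ne0$, and let $\varepsilon>0$. Take
the pair $(\tilde\phi,\tilde A)$ of Lemma \ref{lem:cut}. For large $n$ it equals
$(e^{iN\theta},Nd\theta)$ near the boundary of the square $(-n,n)^2$. There it
is gauge equivalent to the constant pair $(1,0)$, with transition function
$e^{iN\theta}$. It thus defines a section and a connection on a line bundle of
degree $N$ over $T_n$, with energy at most $E(\phi,A)+\varepsilon$.

Lift the minimizer of Lemma \ref{lem:torus} to $\R^2$, trivialize the lifted
bundle, and translate one of the zeros to the origin. The disc $U_n$ projects
injectively to $T_n$. We obtain smooth solutions $(\phi_n,A_n)$ on $U_n$ with
$|\phi_n|\le1$, $\phi_n(0)=0$ and energy at most $E(\phi,A)+\varepsilon$. By
Lemma \ref{lem:comp} there is a solution on $\R^2$ that vanishes at the origin
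and obeys the same energy bound. Theorem \ref{thm:zero} gives
$$\cE\le E(\phi,A)+\varepsilon .$$
Letting $\varepsilon\to0$ proves the inequality.

Now suppose that $E(\phi,A)=\cE$. By Lemma \ref{lem:cut}$(a)$, smooth compactly
supported perturbations do not change the degree. By the inequality just proved
they do not lower the energy. So $(\phi,A)$ is a weak solution of (\ref{GL}),
and by Proposition \ref{prop:reg} we may assume that it is smooth. Since $\phi$
has nonzero winding number on some circle, it has a zero, which we translate to
the origin. The equality case of Theorem \ref{thm:zero} shows that $(\phi,A)$ is
gauge equivalent to $(\phi_0,A_0)$ or $(\bar\phi_0,-A_0)$.

Conversely, these two pairs have energy $\cE$, and their degrees are $1$ and
$-1$. This completes the proof. \qed

\section{Applications to the Ginzburg--Landau equations}

Theorem \ref{thm:zero} does not involve the degree, so it also applies to
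solutions of degree zero, stable or not. This identifies the lowest nonzero
critical level of $E$. We call a pair a {\it vacuum} if it is gauge equivalent
to $(1,0)$.

\begin{thm}\label{thm:gap}
Let $\lambda>1$, and let $(\phi,A)\in\mathcal C$ be a solution of (\ref{GL})
with $E(\phi,A)\le\cE$. Then $(\phi,A)$ is a vacuum, or it is the symmetric
vortex or its conjugate up to a translation and a gauge transformation.
\end{thm}

\begin{proof}
We may assume that the solution is smooth. If $\phi$ has a zero, Theorem
\ref{thm:zero} applies. Otherwise choose the gauge in which $\phi=\rho>0$. By
Lemma \ref{lem:max} and Proposition \ref{prop:reg}$(b)$, the function
$1-\rho^2\in L^2$ is Lipschitz, so it tends to zero at infinity. Hence
$\inf\rho>0$ and $A\in L^2$. In this gauge $J=-\rho^2A$. Testing the last two
equations of (\ref{GL}) with $\eta^2A$, where $\eta\ge0$ is a cutoff function,
we get
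$$\int_{\R^2}\eta^2\big(B^2+\rho^2|A|^2\big)dx
\le2\int_{\R^2}\eta\,|\nabla\eta|\,|B|\,|A|\,dx .$$
Letting $\eta\to1$ with $\sup|\nabla\eta|\to0$ gives $A=0$. Then
$\Delta\rho=\frac\lambda2\rho(\rho^2-1)\le0$. A positive superharmonic function
on $\R^2$ is constant, so $\rho\equiv1$.
\end{proof}

Theorem \ref{thm:1} also gives a sharp scale invariant inequality. For
$|N|=1$ it extends Bogomolny's bound to all $\lambda>1$.

\begin{coro}
Let $\lambda>1$. Every $(\phi,A)\in\mathcal C$ of nonzero degree satisfies
$$\|D\phi\|_{L^2}^2+\sqrt\lambda\,\|B\|_{L^2}\,\big\|1-|\phi|^2\big\|_{L^2}
\ge2\cE ,$$
and the symmetric vortex gives equality.
\end{coro}

\begin{proof}
Pull $(\phi,A)$ back by the dilation $x\mapsto\sigma x$. The degree is
unchanged, so Theorem \ref{thm:1} gives
$$\|D\phi\|_{L^2}^2+\sigma^2\|B\|_{L^2}^2
+\frac\lambda{4\sigma^2}\big\|1-|\phi|^2\big\|_{L^2}^2\ge2\cE .$$
Taking the infimum over $\sigma>0$ yields the inequality. For the vortex this
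infimum is at most the value at $\sigma=1$, which is $2\cE$.
\end{proof}

\end{document}
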